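\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amsmath,amssymb}

\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Dh}{\widehat{D}}
\newcommand{\Fh}{\widehat{F}}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\alg}{alg}
\DeclareMathOperator{\trdeg}{tr\,deg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{statement}[theorem]{Statement}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

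\title{The Zilber-Pink Theorem for Drinfeld modules of finite characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an Ax-Schanuel inequality for the periods of division sequences of a Drinfeld module in a separably closed field. From it we deduce the Zilber-Pink conjecture, for subvarieties of any dimension, in all powers of any Drinfeld module of finite characteristic which does not descend to a finite field. The Mordell-Lang theorem for submodules of finite rank is a special case.
\end{abstract}
\maketitle

\section{Introduction}
Zilber \cite{Zil} and Pink \cite{PinZP} proposed a conjecture which contains both the Manin-Mumford and the Mordell-Lang statements (see also \cite{BMZ}). Its best known form is the following.

\begin{conjecture}[Zilber-Pink]
\label{C:ZP}
Let $X$ be an irreducible subvariety of a complex semiabelian variety, not contained in a proper algebraic subgroup. Then the points of $X$ which lie in algebraic subgroups of codimension greater than $\dim X$ are not Zariski dense in $X$.
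\end{conjecture}

A proof for abelian varieties over $\mathbb{Q}^{\alg}$ was recently announced in \cite{OAI}. In characteristic $p$, Denis \cite{Den} suggested replacing the semiabelian variety by $\Ga^g$, with the diagonal action of a Drinfeld module $\phi$. For $\phi$ of finite characteristic and not defined over a finite field, Scanlon and Ghioca described the intersection of a subvariety with one finitely generated $\phi$-submodule (see \cite{Gh}). We prove the whole Zilber-Pink conjecture for all these Drinfeld modules (Theorem~\ref{T:ZP} and Corollary~\ref{C:points}). There is no restriction on the subvariety, on its field of definition, or on the endomorphisms of $\phi$. The proof is not effective, and it does not apply in generic characteristic.

The points which occur in this problem have unbounded degree and unbounded inseparable degree. We attach to each of them a \emph{period}, in such a way that linear relations among points give linear relations among periods. The latter relations vary in a compact space, and so they survive in an ultraproduct. Coordinates of very different inseparable degrees become, in the limit, points on algebraically independent copies of $\phi$. The rest of this section fixes the notation and proves two facts about fields of characteristic $p$. The second section bounds the number of relations among the periods of such points (Theorem~\ref{T:AS}), and the third section contains the diophantine results.

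Throughout, $K$ is a finitely generated field of characteristic $p$ and $\tau$ is the map $x\mapsto x^p$. For a field $L$ we write $L\{\tau\}$ and $L[[\tau]]$ for the twisted rings of polynomials and of power series, and we let $G_L=\Aut(L^{\alg}/L)$ and $L^{p^\infty}=\bigcap_nL^{p^n}$. Considering minimal polynomials, one sees that $(L^{\sep})^{p^\infty}$ is the algebraic closure of $L^{p^\infty}$. Tuples are columns, on which matrices act from the left. We often use that the rank of a matrix over a division ring is unchanged when the division ring is enlarged.

We fix a Drinfeld module $\phi:A\rightarrow K\{\tau\}$ of finite characteristic $\pp$ (see \cite{Goss}). We assume that $\phi$ has \emph{positive modular transcendence degree}, that is, no conjugate $\gamma^{-1}\phi\gamma$ with $\gamma\in K^{\alg}\setminus\{0\}$ has all its coefficients in $\Fp^{\alg}$. Endomorphisms are taken over $K^{\alg}$.

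\begin{definition}
\label{D:R}
We let $R$ be the set of all elements of $K^{\alg}\{\tau\}$ which commute with some element of $\End(\phi)$ of positive degree in $\tau$.
\end{definition}

The structure of $R$ is given by \cite[Theorem 1.2]{PinII} (see also \cite[Section 6]{DP}).

\begin{theorem}[Pink]
\label{T:Pink}
There is an infinite subring $B$ of the center of $\End(\phi)$ such that $R$ is the commutant of $B$ in $K^{\alg}\{\tau\}$. The ring $R$ is an order in a finite dimensional division algebra $D$ with center $F=\Frac(B)$.
\end{theorem}

\begin{definition}
Let $y$ be a $g$-tuple from a field containing $K^{\alg}$. It is \emph{independent} if $by\ne0$ for every nonzero row $b\in R^g$, and \emph{independent modulo} a field $k$ if $by\notin k$ for every such $b$. Its \emph{rank} $\rk(y)$ is the dimension over $D$ of $D\otimes_R\sum_iRy_i$.
\end{definition}

Ranks and transcendence degrees are preserved by isogenies, so we may normalize $\phi$. By \cite[Proposition 4.7.19]{Goss}, the action of $B$ is isogenous to a Drinfeld module over the integral closure of $B$. We replace $\phi$ by this module, which does not change $D$. Then $F=\Frac(A)$, the ring $R=\End(\phi)$ has center $A$, and $R$ is the commutant of $\phi_a$ for every nonconstant $a\in A$. We choose $t\in A$ generating a positive power of $\pp$. After conjugating $\phi$ and enlarging $K$, we have $R\subset K\{\tau\}$ and
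$$f:=\phi_t=c_h\tau^h+\dots+c_{r-1}\tau^{r-1}+\tau^r,\qquad c_h\ne0,\quad h\ge1.$$
Some $c_i$ is transcendental over $\Fp$, and in particular $h<r$. Otherwise the torsion of $\phi$, and of every isogenous module, would be a scalar multiple of $\Fp^{\alg}$, and the original module would descend to $\Fp^{\alg}$. We keep this normalization until the end of Section~\ref{S:periods}. It is preserved if we replace $K$ by a finitely generated extension, or $t$ by a power of $t$. Under it, \cite[Theorem 1.2]{DP} gives the following.

\begin{theorem}[Devic-Pink]
\label{T:DP}
For each prime $\qq\ne\pp$ of $A$, the image of $G_K$ on the rational $\qq$-adic Tate module of $\phi$ contains an open subgroup of the group of elements of reduced norm $1$ in the commutant of $R$.
\end{theorem}

We fix a unit $w\in K^{\sep}[[\tau]]$ such that
\begin{equation}
\label{E:w}
wf=\tau^hw;
\end{equation}
its coefficients are found successively by solving separable equations. For $\alpha\in R$, the series $\overline{\alpha}=w\alpha w^{-1}$ commutes with $\tau^h$, so it lies in the compact ring $\OO=\mathbb{F}_{p^h}[[\tau]]$. Let $\Dh=R\otimes_{\Fp[t]}\Fp((t))$. Since $\pp$ is the only zero of $t$, this is a simple algebra whose center is the completion $\Fh$ of $F$ at $\pp$. The map $\alpha\mapsto\overline{\alpha}$ embeds it in $\mathbb{F}_{p^h}((\tau))$. Hence $\Dh$ is a division ring.

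\begin{definition}
For a field $L$ of characteristic $p$, we let $\MM(L)=\varprojlim_nL/L^{p^n}$, the quotients being those of additive groups.
\end{definition}

The natural map $L\rightarrow\MM(L)$ has kernel $L^{p^\infty}$. If $k\subset L$ is a perfect field, then $\MM(L)$ is a torsion-free left $k[[\tau]]$-module. Every nonzero element of $k[[\tau]]$ is a unit times a power of $\tau$, so linear algebra over this ring works as over a discrete valuation ring.

The next result is an analogue of Ax's theorem \cite{Ax}. It is a version, for fields, of results of Kowalski on formal maps \cite{Ko1,Ko2}. We give a direct proof, which allows $U/L$ to be inseparable.

\begin{proposition}
\label{P:Ax}
Let $L\subset U$ be fields of characteristic $p$ such that $k:=U^{p^\infty}\subset L$ and $U=U^pL$. Suppose that $[L:L^p]=p^m$ is finite, and let $[U:U^p]=p^e$. Then the kernel of $\MM(L)\rightarrow\MM(U)$ has rank at most $m-e$ over $k[[\tau]]$.
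\end{proposition}

\begin{proof}
Let $\omega_1,\dots,\omega_l$ be in the kernel, and let $\omega_{j,n}\in L$ represent $\omega_j$ modulo $L^{p^n}$. The field $L_n=L^{p^n}(\omega_{1,n},\dots,\omega_{l,n})$ is contained in $U^{p^n}$, and $L_{n+1}=L_n^p(\omega_{1,N},\dots,\omega_{l,N})$ for every $N>n$. Thus the fields $L_n$ decrease, and
$$[L_{n+1}:L_{n+2}]\le[L_n^p:L_{n+1}^p]=[L_n:L_{n+1}].$$
So these degrees take a constant value $p^{e'}$ for $n\ge n_0$. As $U=U^{p^n}L$, we have $[L:L_n]\ge[U:U^{p^n}]=p^{ne}$, which gives $e'\ge e$. We will show that the $\omega_j$ span a module of rank at most $d=m-e'$.

The sequences $(\omega_{j,n+n_0})_n$ define elements of $\MM(L_{n_0})$ which map to the $\omega_j$, and the fields attached to them are the $L_{n+n_0}$. Also $[L_{n_0}:L_{n_0}^p]=p^m$. We will not use the equality $U=U^pL$ again, so we may replace $L$ by $L_{n_0}$. Now $[L_n:L^{p^n}]=p^{nd}$ for all $n$. After renumbering, $\omega_{1,n},\dots,\omega_{d,n}$ are $p$-independent in $L$ for $n=1$, hence for all $n\ge1$. Comparing degrees, we get $L_n=L^{p^n}(\omega_{1,n},\dots,\omega_{d,n})$.

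Let $\mathcal N$ be the module of those $\eta\in\MM(L)$ with $\eta_n\in L_n$ for all $n$. It contains every $\omega_j$. For $\eta\in\mathcal N$, the differential $\mathrm{d}\eta:=\mathrm{d}\eta_n\in\Omega_{L/\Fp}$ does not depend on $n\ge1$. Writing $\eta_n$ as a polynomial in $\omega_{1,n},\dots,\omega_{d,n}$ over $L^{p^n}$, we obtain $\mathrm{d}\eta=\sum_{j\le d}b_j\,\mathrm{d}\omega_j$ with $b_j\in L_n$. The $b_j$ are unique, so they lie in $\bigcap_nL_n=k$. Therefore $\eta=\sum_{j\le d}b_j\omega_j+\tau\eta'$ for some $\eta'\in\MM(L)$.

The monomials in $\omega_{1,n+1},\dots,\omega_{d,n+1}$ with exponents less than $p$ span $L_{n+1}$ over $L_n^p$ and are linearly independent over $L^p$. Hence $L_{n+1}\cap L^p=L_n^p$, and so $\eta'\in\mathcal N$. Repeating the argument, we find $\eta\in\sum_{j\le d}k[[\tau]]\omega_j$.
\end{proof}

\begin{lemma}
\label{L:additive}
Let $L$ be finitely generated over an algebraically closed field $k$. If $y_1,\dots,y_n\in L$ are linearly independent over $k\{\tau\}$ in $L/k$, then they are linearly independent over $k[[\tau]]$ in $\MM(L^{\sep})$.
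\end{lemma}

\begin{proof}
Suppose that $Py=0$ for a row $P$ over $k[[\tau]]$, and let $P_m$ be the truncation of $P$ modulo $\tau^m$. Then $P_my=v_m^{p^m}$ with $v_m\in L$. On a normal projective model of $L$, an effective divisor which bounds the poles of all the $y_i$ also bounds those of all the $v_m$. So the $y_i$ and the $v_m$ lie in a finitely generated $k\{\tau\}$-submodule of $L/k$. This submodule is torsion-free, hence free. The matrix $\Theta$ expressing $y$ in a basis has independent rows, and $P\Theta\equiv0\pmod{\tau^m}$ for all $m$. Thus $P=0$.
\end{proof}

\section{Periods of division sequences associated to Drinfeld modules}
\label{S:periods}

\begin{definition}
A \emph{division sequence} of $x$ is a sequence $\tilde x=(x^{(n)})_{n\ge0}$ with $x^{(0)}=x$ and $f(x^{(n+1)})=x^{(n)}$. We denote by $T$ the group of division sequences of $0$, and we let $V=T[1/t]$.
\end{definition}

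The group $T$ is a free $\Fp[[t]]$-module of rank $r-h$, and $V$ carries commuting actions of $\Dh$ and $G_K$. For a $g$-tuple $x$ from a field $L\supset K$, with chosen division sequences, we have the Kummer cocycle
$$\kappa_x:G_L\rightarrow T^g,\qquad\kappa_x(\sigma)=\sigma\tilde x-\tilde x.$$
Our first goal is to show that its image is large. Theorem~\ref{T:DP} says nothing about the prime $\pp$. To reach this prime we use a linear disjointness argument, which is an equal characteristic counterpart of the ideas of de Jong \cite{dJ}, Tsuzuki \cite{Tsu} and D'Addezio \cite{DAd} on extremal slopes.

We let $\tau$, $R$ and $G_K$ act on $K^{\alg}((t))$ through the coefficients. A division sequence of $x\in K^{\alg}$ is then the same as a solution $X=\sum_{n\ge0}x^{(n+1)}t^n$ of $(f-t)X=x$, and $V$ is the kernel of $f-t$. We let $\Lambda=K\otimes_{\Fp}\Fp((t))$. This is the ring of those series in $K((t))$ which have only finitely many distinct coefficients.

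Let $u_1,\dots,u_\nu$ be a transcendence basis of $K$, let $u_0$ be a new variable, and let $S=\Fp[u_0,u_0u_1,\dots,u_0u_\nu]$. Let $S_d$ be the set of all $y\in K^{\alg}$ such that $yu_0^d$ is integral over $S$.

\begin{definition}
A subset of $K^{\alg}$ is \emph{bounded} if it lies in $\delta^{-1}S_d$ for some $d\ge0$ and some nonzero $\delta\in\Fp[u_1,\dots,u_\nu]$. A series is \emph{bounded} if the set of its coefficients is bounded.
\end{definition}

Finite sets are bounded, and so are sums, products and $\Fp$-spans of bounded sets. Division sequences are bounded as well. Indeed, suppose that $\delta$, $\delta x$ and all the $\delta c_i$ lie in $S_d$, and that $f(y)=x$. Multiplying this equation by $(\delta u_0^d)^{p^r}$ shows that $\delta y\in S_d$.

\begin{lemma}
\label{L:bounded}
Bounded subsets of $K$ are finite. If a set of tuples of bounded series satisfies a common nontrivial linear relation over $K((t))$, then it satisfies one over $\Lambda$.
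\end{lemma}

\begin{proof}
By \cite[Theorem 1]{Hoc}, the polynomial ring $S$ is a direct summand of each of its module-finite extension rings. So each finite graded extension of $S$ inside $\bigoplus_dS_du_0^d$ has a nonempty finite set of graded $S$-linear retractions onto $S$. An element of the inverse limit of these sets gives an $\Fp(u_1,\dots,u_\nu)$-linear form $\lambda_0$ on $K^{\alg}$ with $\lambda_0(1)=1$, which maps $S_d$ to polynomials of degree at most $d$. The pairing $(b,y)\mapsto\lambda_0(by)$ on $K$ is nondegenerate. Hence there is a unique map $\lambda:K^{\alg}\rightarrow K$ such that $\lambda_0(b\lambda(y))=\lambda_0(by)$ for all $b\in K$. It is $K$-linear, it is the identity on $K$, and it takes finitely many values on each bounded set. This proves the first assertion.

Apply $\lambda$ to the coefficients of series. As $Y$ runs through the given tuples and $\beta$ runs through $K^{\alg}$, the tuples $\lambda(\beta Y)$ have entries in $\Lambda$ and satisfy the given relation. So they span a proper subspace over $\Frac(\Lambda)$, and some nonzero row $b$ over $\Lambda$ kills all of them. Then $\lambda(\beta\,bY)=0$ for every $\beta$, which forces $bY=0$.
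\end{proof}

\begin{lemma}
\label{L:motive}
Let $W$ be a set of $g$-tuples from a $K((t))\{\tau\}$-module, with all entries killed by $f-t$. Suppose that the elements $\tau^iY_j$, for $0\le i<r$ and $1\le j\le g$, satisfy a nontrivial linear relation over $\Lambda$, the same for all $Y\in W$. Then $W$ is killed by a nonzero row $a\in\Dh^g$.
\end{lemma}

\begin{proof}
Let $t$ act on $K\{\tau\}$ as right multiplication by $f$. Then $K\{\tau\}$ is free over $K[t]$ with basis $1,\dots,\tau^{r-1}$. Let $M=K\{\tau\}\otimes_{K[t]}K(t)$. It is a simple $K(t)\{\tau\}$-module, because nonzero left ideals of $K\{\tau\}$ have finite codimension.

The endomorphisms of $M$ are the right multiplications by elements of $D$. To see this, let $\theta$ be an endomorphism. The elements of $K\{\tau\}$ which $\theta$ maps into $K\{\tau\}$ form a nonzero left ideal stable under $t$. The roots of its generator form a finite $f$-stable group, so the ideal contains $\phi_b$ for some nonzero $b\in\Fp[t]$. Then $b\theta$ is right multiplication by an additive polynomial which commutes with $f$, that is, by an element of $R$.

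The annihilator of $W$ is a nonzero submodule of $\left(\Lambda\{\tau\}/\Lambda\{\tau\}(f-t)\right)^g$. After inverting $K[t]\setminus\{0\}$, it becomes a nonzero submodule of $\left(M\otimes_{\Fp(t)}\Fp((t))\right)^g$, which is a direct sum of copies of $M$. So it contains the image of a nonzero homomorphism from $M$. Such a homomorphism sends $1$ to a nonzero element $a\in\Dh^g$. Since nonzero elements of $K[t]$ are invertible in $K((t))$, the row $a$ kills $W$.
\end{proof}

\begin{proposition}
\label{P:linear}
(i) Each proper $G_K$-stable $\Fp((t))$-subspace $W\subset V^g$ is killed by a nonzero row $a\in\Dh^g$.

(ii) If $x\in K^g$ is independent and $a\in\Dh^g$ is a nonzero row, then $a\kappa_x$ does not vanish identically on $G_K$.
\end{proposition}

\begin{proof}
Write $f=f_0\tau^h$. There is a factorization $f-t=f''f'$ in $K[[t]]\{\tau\}$, where $f'$ is monic of degree $h$, $f''$ has degree $r-h$, and $f'\equiv\tau^h$, $f''\equiv f_0$ modulo $t$. Indeed, each step of Hensel's lemma asks us to write a given polynomial as $\alpha\tau^h+f_0\beta$ with $\deg\beta<h$, and this is possible because $f_0$ is a unit of $K[[\tau]]$. As $f_0$ is separable,
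\begin{equation}
\label{E:sep}
(f-t)Y\in K((t))\quad\text{implies}\quad f'Y\in K^{\sep}((t)).
\end{equation}

(i) Consider the vectors $(\tau^if'Y_j)_{0\le i<r-h,\,1\le j\le g}$ for $Y\in W$. Their span over $K^{\sep}((t))$ has dimension at most $\dim W<(r-h)g$. It is $G_K$-stable, so its reduced echelon basis has entries in $K((t))$. Hence these vectors satisfy a common nontrivial relation over $K((t))$. This is a nontrivial relation among the $\tau^iY_j$ with $i<r$. Lemmas~\ref{L:bounded} and~\ref{L:motive} now give $a$.

(ii) Lift $a$ to a row $a'$ over $R\otimes_{\Fp}\Fp((t))$. Let $X$ be the tuple of series attached to $\tilde x$, and let $Y=a'X$. Then $Y$ is bounded and $(f-t)Y=a'x\in\Lambda$. If $a\kappa_x=0$, then $G_K$ fixes $Y$, and so $f'Y\in K((t))$ by \eqref{E:sep}. By Lemma~\ref{L:bounded}, the series $1,Y,\dots,\tau^hY$ are linearly dependent over $\Lambda$. Because $h<r$, Lemma~\ref{L:motive} applies to the class of $Y$ in $K^{\alg}((t))/K((t))$. This class is killed by a nonzero element of the division ring $\Dh$, so it is zero. Being bounded, $Y$ lies in $\Lambda$.

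Thus $a$ is in the kernel of the map
$$\Dh^g\longrightarrow\Lambda/(f-t)\Lambda=K\otimes_{\Fp[t]}\Fp((t))$$
induced by $b\mapsto bx$, where $t$ acts on $K$ through $f$. Since $x$ is independent and $\Fp((t))$ is flat over $\Fp[t]$, this map is injective. This is a contradiction.
\end{proof}

In characteristic $p$, a closed subgroup of $T^g$ need not be a module over $\Fp[[t]]$. The following result removes this difficulty.

\begin{proposition}
\label{P:subgroups}
A closed $G_K$-stable subgroup of $T^g$ is either open or killed by a nonzero row $a\in\Dh^g$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{P:linear}(i) to the span of the orbit of a $\Dh$-basis of $V$. We find that the image of $G_K$ spans the central simple $\Fh$-algebra $\mathcal B=\End_{\Dh}(V)$ over $\Fp((t))$. Let $\mathcal A$ be the closed subring generated by this image. It is compact and prime, it satisfies a polynomial identity, and its center is $Z=\mathcal A\cap\Fh$. By Posner's theorem \cite[Theorem 13.6.5]{MR}, $E\mathcal A$ is a central simple algebra over $E=\Frac(Z)$. Hence $\mathcal B=E\mathcal A\otimes_E\Fh$, and the reduced characteristic polynomial of each element of $G_K$ has coefficients in $E$.

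Choose a normal model of $K$ over which $\phi$ has good reduction and $c_h$ is a unit. For a closed point $z$, let $\pi_z$ be the Frobenius endomorphism of the reduction at $z$. Recall from \cite[Section 4.12]{Goss} that $F(\pi_z)$ is a field, and let $\mu_z$ be the minimal polynomial of $\pi_z$ over $F$. Its roots are transcendental over $\Fp$. Since $\pi_z$ is a purely inseparable isogeny, $\mu_z(0)$ generates a positive power of $\pp$. Reduction is bijective on the roots of $f^n$, so a Frobenius element at $z$ acts as $\pi_z$ on $V$, as well as on the Tate modules at the primes $\qq\ne\pp$. Its eigenvalues on the $\Fh$-space $V$ are therefore roots of $\mu_z$. It follows that $Z$ is infinite. So $Z\supset\Fp[[\varpi]]$ for some nonzero $\varpi$ of positive valuation, and $E=Z[1/\varpi]$ is a closed subfield of finite index in $\Fh$.

\emph{Claim.} The field $E$ contains a positive power of $t$.

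Let $\theta$ be an automorphism of $\Fh^{\alg}$ over $E$. It permutes the eigenvalues of each Frobenius element, so $\mu_z$ and $\theta(\mu_z)$ have a common root for every $z$. This root is transcendental over $\Fp$. Hence $F'=F\cdot\theta(F)$ is a finite extension of $F$. Choose a prime $\qq\ne\pp$ which splits $D$ and which splits completely in the maximal separable subextension of $F'/F$. The commutant in Theorem~\ref{T:DP} is then a matrix algebra over $F_\qq$. Every open subgroup of its special linear group contains matrices with separable irreducible characteristic polynomial, and this condition is open. By Theorem~\ref{T:DP} and the Chebotarev density theorem, some $\mu_z$ is separable and irreducible over $F_\qq$, hence over $F'$. For this $z$, the common root forces $\theta(\mu_z)=\mu_z$. So $\theta$ fixes $\mu_z(0)$, and therefore it fixes a positive power of $t$. As there are only finitely many restrictions $\theta|_{\Fh}$, some positive power of $t$ is purely inseparable over $E$. The Claim follows.

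Let $t^m\in E$. A closed $G_K$-stable subgroup $H\subset T^g$ is a $Z$-module, so it is open in $H[1/\varpi]$, which is a vector space over $E\supset\Fp((t^m))$. We conclude by Proposition~\ref{P:linear}(i), with $t^m$ in place of $t$. This replacement changes neither $V$ nor $\Dh$.
\end{proof}

\begin{corollary}
\label{C:Kummer}
Let $L$ be finitely generated over $K$, and let $x\in L^g$ be independent modulo $K^{\alg}$. Then $\kappa_x$ maps $N=\Aut(L^{\alg}/K^{\alg}L)$ onto an open subgroup of $T^g$.
\end{corollary}

\begin{proof}
The restriction of $\kappa_x$ to $N$ is a continuous $G_L$-equivariant homomorphism. If its image is not open, Proposition~\ref{P:subgroups} gives $a\ne0$ such that $a\kappa_x(\sigma)$ depends only on the restriction of $\sigma\in G_L$ to $K^{\alg}$. Let $(L',\tilde x')$ be a copy of $(L,\tilde x)$ over $K^{\alg}$, with $L'$ algebraically independent from $L$ over $K$. Then $a\kappa_{x'}$ is given by the same function of $\sigma|_{K^{\alg}}$. So $a\kappa_{x-x'}$ vanishes on $G_{LL'}$. But $x-x'$ is independent, which contradicts Proposition~\ref{P:linear}(ii) for the field $LL'$.
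\end{proof}

The next lemma shows that the torsion of $\phi$ detects whether $\phi$ descends to a given algebraically closed field.

\begin{lemma}
\label{L:moving}
Let $L\supset K$ be finitely generated over an algebraically closed field $k$, and suppose that some $c_i$ is not in $k$. Then (i) some element of $T$ has a term outside $L^{\sep}$, and (ii) $G_L$ acts nontrivially on $T$.
\end{lemma}

\begin{proof}
(i) Each root of the monic polynomial $f^n$ has multiplicity $p^{hn}$. If all these roots are in $L^{\sep}$, then the coefficients of $f^n$ are $p^{hn}$-th powers in $L^{\sep}$. Let $j$ be the largest index with $c_j\notin k$. The coefficient of $\tau^{r(n-1)+j}$ in $f^n$ is congruent modulo $k$ to $(1+\tau^r+\dots+\tau^{r(n-1)})(c_j)$. This operator is invertible modulo $\tau^{hn}$, so $c_j$ is a $p^{hn}$-th power. This cannot hold for all $n$.

(ii) After a finite extension of $L$, we conjugate $f$ to a polynomial $\sum_{i\ge h}b_i\tau^i$ with $b_h=1$. Some $b_i$ is not in $k$, so $v(b_i)<0$ for some valuation $v:L^\times\rightarrow\mathbb{Z}$. Extend $v$ to $L^{\alg}$, and let $\psi(s)=\min_i(v(b_i)+p^is)$. This function has a unique fixed point $s_0$, and $s_0>0$. Since $p^hs_0>\psi(s_0)$, its slopes near $s_0$ are at least $p^{h+1}$.

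The largest valuation $s_1$ of a nonzero root satisfies $\psi(s_1)=p^hs_1>s_1$, so $s_1>s_0$. Using Newton polygons, we continue such a root to a division sequence whose terms have valuations $s_{n+1}=\psi^{-1}(s_n)$. These decrease to $s_0$, and $0<s_n-s_{n+1}=O(p^{-(h+1)n})$. If $G_L$ fixed this sequence, then the $p^{hn}$-th power of its $n$-th term, being separable over $L$, would lie in $L$. We would get $s_n\in p^{-hn}\mathbb{Z}$ for all $n\ge1$, which is impossible.
\end{proof}

We now define the periods. They play the role of Serre-Tate coordinates, and of the Manin map in characteristic $p$ (compare \cite{Vol}). Let $U\supset K^{\sep}$ be a separably closed field. Then $U^{\alg}/U$ is a $U[[\tau]]$-module, because $\tau$ is locally nilpotent on it. If $x\in U$, then $(x^{(n)})^{p^{hn}}\in U$ for every division sequence of $x$.

\begin{definition}
\label{D:period}
The \emph{period} $\Pi(\tilde x)\in\MM(U)$ of a division sequence of $x\in U$ is the element whose class modulo $U^{p^{hn}}$ is $(wx^{(n)})^{p^{hn}}$, for every $n$.
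\end{definition}

These classes are compatible by \eqref{E:w}. The map $\Pi$ is additive, it commutes with extensions of $U$, and
\begin{equation}
\label{E:linear}
\Pi(\alpha\tilde x)=\overline{\alpha}\,\Pi(\tilde x)\quad\text{for }\alpha\in R.
\end{equation}
In particular, it is continuous on $T$. As $w$ is a unit, $\Pi(\tilde x)=0$ if and only if every $x^{(n)}$ lies in $U$. Finally, \eqref{E:w} gives
\begin{equation}
\label{E:constant}
\Pi(\tilde x)=wx\quad\text{if }K\subset U^{p^\infty}.
\end{equation}

\begin{proposition}
\label{P:independent}
Let $k$ and $L$ be as in Lemma~\ref{L:moving}, and let $x\in L^g$ be independent modulo $K^{\alg}$. If $P$ is a row over $k[[\tau]]$ such that $P\,\Pi(\tilde x)\in\MM(L^{\sep})$ is fixed by $G_L$, then $P=0$.
\end{proposition}

\begin{proof}
Choose finitely generated fields $k_0\subset k$ and $L_0\supset k_0K(x)$ such that $L=kL_0$, and such that $k$ and $L_0$ are algebraically independent over $k_0$. The image of $G_L$ in $G_{L_0}$ is $H=\Aut(L_0^{\alg}/k_0^{\alg}L_0)$. Both $H$ and $N=\Aut(L_0^{\alg}/K^{\alg}L_0)$ are normal in $G_{L_0}$. So for $\sigma\in H$ and $\sigma'\in N$, the commutator $\sigma\sigma'\sigma^{-1}\sigma'^{-1}$ comes from an element of $G_L$ which fixes $w$. The value of $\kappa_x$ at this commutator is $(\sigma-1)\kappa_x(\sigma')$. Hence
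$$P\,\Pi\big((\sigma-1)\kappa_x(\sigma')\big)=0.$$
By Corollary~\ref{C:Kummer}, $\kappa_x(N)\supset t^nT^g$ for some $n$. Thus every entry of $P$ kills $\Pi(T')$, where $T'$ is the closed subgroup generated by the $(\sigma-1)t^nT$ for $\sigma\in H$. The group $T'$ is $G_{L_0}$-stable, and it is nonzero by Lemma~\ref{L:moving}(ii). So it is open in $T$, by Proposition~\ref{P:subgroups}. Lemma~\ref{L:moving}(i) now shows that $\Pi(T')\ne0$. Since $\MM(L^{\sep})$ is torsion-free, $P=0$.
\end{proof}

We can now prove our Ax-Schanuel inequality. It concerns $\phi$ together with finitely many copies of $\phi$ which are defined over the field of constants.

\begin{theorem}
\label{T:AS}
Let $U\supset K^{\sep}$ be separably closed, with $[U:U^p]=p^e$. Let $k=U^{p^\infty}$ and suppose that some $c_i$ is not in $k$. Let $\iota_1,\dots,\iota_s:K^{\sep}\rightarrow k$ be embeddings whose images are algebraically independent over $\Fp$, and let $R_j=\iota_j(R)$ and $w_j=\iota_j(w)$.

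Let $x,z_1,\dots,z_s$ be tuples from $U$. Assume that $x$ is independent modulo $K^{\alg}$, and that $bz_j\notin k$ for each $j$ and each nonzero row $b$ over $R_j$. Let $L\subset U$ be a finitely generated extension of $k$ which contains $K$ and these tuples, and which satisfies $U=U^pL$. If a matrix $a$ over $\OO$ kills the tuple
$$\omega=\big(\Pi(\tilde x),w_1z_1,\dots,w_sz_s\big)$$
in $\MM(U)$, then the rank of $a$ is at most $\trdeg_kL-e$.
\end{theorem}

\begin{proof}
After row operations, we may assume that $a=\left(\begin{smallmatrix}a_0&*\\0&a'\end{smallmatrix}\right)$, where the first block of columns corresponds to $x$, and where both $a_0$ and $a'$ have independent rows. By Proposition~\ref{P:Ax}, it is enough to prove that the entries of $a\omega$ are linearly independent over $k[[\tau]]$ in $\MM(L^{\sep})$.

\emph{Step 1.} We reduce to a statement about one matrix. Let $z=(z_1,\dots,z_s)$. The $k\{\tau\}$-submodule of $L/k$ generated by the entries of $z$ is free, with a basis $\eta=(\eta_1,\dots,\eta_n)$. Write $z_j\equiv\Theta_j\eta$ modulo $k$. Let $\Theta$ be the matrix with blocks of rows $\Theta_j$, let $\mathbf w$ be the diagonal matrix which is $w_j$ on the $j$-th block, and let
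$$J=a'\mathbf w\Theta.$$
Suppose that $(P,P')a\omega=0$ in $\MM(L^{\sep})$. Since $G_L$ fixes each $w_jz_j$, Proposition~\ref{P:independent} gives $Pa_0=0$, so $P=0$. Then $P'J\eta=0$, and $P'J=0$ by Lemma~\ref{L:additive}. Let $l$ be the number of rows of $J$ and let $l'$ be its rank over $k((\tau))$. It remains to show that $l\le l'$.

We know that $J\eta=0$ in $\MM(U)$. On the other hand, $b\Theta_j\eta=bz_j\ne0$ in $\MM(U)$ for every nonzero row $b$ over $R_j$. Therefore
\begin{equation}
\label{E:rowspace}
b\Theta_j\text{ is not in the row space of }J\text{ over }k((\tau)).
\end{equation}

\emph{Step 2.} We realize the kernel of $J$ in a new field, in which the copies of $\phi$ are no longer constant. Let $K'\subset k$ be a finitely generated field containing all the $\iota_j(K)$ and the coefficients of $\Theta$, and let $\nu'=\trdeg_{\Fp}K'$. Let $\Xi$ be an $n\times(n-l')$ matrix over $K'^{\alg}[[\tau]]$ whose columns are a basis of the right kernel of $J$. This kernel is a direct summand, so the constant term of $\Xi$ has rank $n-l'$. Take new variables $\xi=(\xi_1,\dots,\xi_{n-l'})$ and put $y=\Xi(\xi)$. Let $C$ be the image of the homomorphism
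$$K'^{\sep}[[Y_1,\dots,Y_n]]\longrightarrow K'^{\alg}[[\xi]],\qquad Y_i\mapsto y_i.$$
It is a complete noetherian local domain. Its maximal ideal generates the ideal $(\xi)$, so $d:=\dim C\ge n-l'$ by Krull's height theorem.

Let $U'=\Frac(C)^{\sep}$. By Cohen's structure theorem, $C$ is finite over a power series ring in $d$ variables over $K'^{\sep}$. It follows that
\begin{equation}
\label{E:newfield}
[U':U'^p]=p^{\nu'+d},\qquad U'^{p^\infty}=\Fp^{\alg}.
\end{equation}
Also $U'=U'^pK'(y)$, by the definition of $C$.

Let $x_j=\Theta_jy$. By \eqref{E:rowspace}, for each nonzero row $b$ over $R_j$ the series $bx_j=b\Theta_j\Xi(\xi)$ is nonconstant. So $x_j$ is independent modulo $\iota_j(K)^{\alg}$, for the Drinfeld module $\iota_j(\phi)$. Its entries lie in the maximal ideal of $C$, and the convergent series
$$x_j^{(m)}=w_j^{-1}\big((w_jx_j)^{1/p^{hm}}\big)$$
define division sequences $\tilde x_j$ for $\iota_j(f)$. Let $\Pi_j$ be the period map of $\iota_j(\phi)$. By construction, $\Pi_j(\tilde x_j)$ is the class in $\MM(U')$ of the tuple $w_jx_j$ from $C$. As $Jy=0$, we conclude that
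\begin{equation}
\label{E:newperiods}
a'\big(\Pi_1(\tilde x_1),\dots,\Pi_s(\tilde x_s)\big)\in\MM\big(K'(y)^{\sep}\big)^l
\end{equation}
maps to zero in $\MM(U')^l$.

\emph{Step 3.} We claim that the entries of all the $\Pi_j(\tilde x_j)$ are linearly independent over $\Fp^{\alg}[[\tau]]$ in $\MM(K'(y)^{\sep})$. Suppose that $\sum_iP_i\Pi_i(\tilde x_i)=0$ and fix $j$. Let $k_j$ be the algebraic closure of the field generated by the $\iota_i(K)$ with $i\ne j$, and let $L_j=k_jK'(y)$. By \eqref{E:constant}, the terms with $i\ne j$ are fixed by $G_{L_j}$ in $\MM(L_j^{\sep})$. By our hypothesis on the embeddings, some coefficient of $\iota_j(f)$ is not in $k_j$. Proposition~\ref{P:independent}, applied to $\iota_j(\phi)$, gives $P_j=0$.

So the $l$ entries of \eqref{E:newperiods} are linearly independent. Proposition~\ref{P:Ax} and \eqref{E:newfield} yield
$$l\le\trdeg_{\Fp}K'(y)-(\nu'+d)\le n-d\le l'.\qedhere$$
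\end{proof}

\section{Zilber-Pink conjecture for Drinfeld modules}
In this section $\phi$ is again an arbitrary Drinfeld module of finite characteristic and positive modular transcendence degree, and $R$ is as in Definition~\ref{D:R}. Varieties are taken over an arbitrary algebraically closed field $\Omega\supset K^{\alg}$.

\begin{definition}
\label{D:special}
A subvariety of $\Ga^g$ is \emph{special} if it is an irreducible component of the kernel of a matrix over $R$. For an irreducible subvariety $Y$, we let $\langle Y\rangle$ be the smallest special subvariety containing $Y$. The \emph{defect} of $Y$ is $\delta(Y)=\dim\langle Y\rangle-\dim Y$. If $Y\subset X$, we call $Y$ \emph{optimal} in $X$ when every irreducible $Y'$ with $Y\subsetneq Y'\subset X$ has $\delta(Y')>\delta(Y)$.
\end{definition}

The kernel of a matrix of rank $l$ over $D$ has dimension $g-l$. Hence $\dim\langle Y\rangle$ is the rank of a generic point of $Y$. Special subvarieties are translates of connected algebraic subgroups by torsion points. Every connected algebraic subgroup stable under $\phi$ is special, by the semisimplicity argument of Lemma~\ref{L:motive}. We use the formulation of the conjecture due to Habegger and Pila \cite{HP}.

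\begin{statement}[Zilber-Pink statement for $\phi$]
\label{S:ZP}
Every subvariety of $\Ga^g$ contains only finitely many optimal subvarieties.
\end{statement}

The closest earlier result is the following one. Its first assertion is due to Scanlon and its second to Ghioca; both can be found in \cite[Section 3]{Gh}.

\begin{theorem}[Scanlon, Ghioca]
\label{T:SG}
The intersection of a subvariety of $\Ga^g$ with a finitely generated $\phi$-submodule of $\Ga^g(K^{\alg})$ is a finite union of cosets of subgroups. If only finitely many $a$-power torsion points are separable over $K$, for some nonconstant $a\in A$, then these subgroups can be taken to be stable under a power of $\phi_a$.
\end{theorem}

Ghioca and Scanlon \cite{GS} studied an adelic refinement of this theorem. In generic characteristic, Scanlon \cite{Sca} proved the Manin-Mumford statement (see \cite{BNS} for an approach by point counting), and cases of the Mordell-Lang statement were obtained in \cite{Gh,Gh2,GT}. Unlikely intersections in $\Ga^g$ were considered by Brownawell and Masser, who treated curves in $\Ga^3$ for the Frobenius action \cite{BM1} and for the Carlitz module \cite{BM2}. Our main result is the following.

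\begin{theorem}
\label{T:ZP}
Let $\phi$ be a Drinfeld module of finite characteristic and positive modular transcendence degree, and let $X\subset\Ga^g$ be an irreducible subvariety. Then the union of all irreducible $Y\subset X$ with $\delta(Y)<\delta(X)$ is not Zariski dense in $X$. Consequently, Statement~\ref{S:ZP} holds for $\phi$.
\end{theorem}

We derive it from an inequality in ultrapowers. Kowalski \cite{Ko3} recently combined an Ax-Schanuel inequality for $\mathbb{G}_m$ with $p$-adic ultralimits of relations, and announced applications to Drinfeld exponentials and to unlikely intersections. Step~2 below takes limits of relations in the same way. For $\mathbb{G}_m$ the following statement is false, because of the graphs of the powers of the Frobenius. In our case the Frobenius carries $\phi$ to a different Drinfeld module.

\begin{proposition}
\label{P:ultra}
Let $(y_i)_{i\in I}$ be $g$-tuples from $K^{\alg}$, each of rank at most $\rho$. Let $x$ be their class in the ultrapower of $K^{\alg}$ by an ultrafilter on $I$. Then
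$$\rk(x)\le\rho+\trdeg_KK(x).$$
\end{proposition}

\begin{proof}
The assertion is invariant under isogenies and finite extensions of $K$, so we normalize $\phi$ as in Section~1. In the first two steps we assume that $x$ is independent modulo $K^{\alg}$, and we prove the weaker inequality
\begin{equation}
\label{E:weak}
g\le\rho+r+\trdeg_KK(x).
\end{equation}
Let $\nu=\trdeg_{\Fp}K$, let $U$ be the ultrapower of $K^{\sep}$, and let $k=U^{p^\infty}$. Then $U=U^pK$, $[U:U^p]=p^\nu$ and $k\cap K^{\sep}=\Fp^{\alg}$. In particular, some $c_i$ is not in $k$.

\emph{Step 1.} We sort the coordinates by their inseparability. For $y\in K^{\alg}$, let $\epsilon(y)$ be the least $n\ge0$ with $y^{p^n}\in K^{\sep}$. On the ultrapower, $\epsilon$ takes values in the nonstandard natural numbers. Two such numbers have the same \emph{level} if they differ by a standard integer, and the levels are totally ordered. We have $\epsilon(y+y')\le\max(\epsilon(y),\epsilon(y'))$. For each nonzero $\alpha\in R$, the difference $\epsilon(y)-\epsilon(\alpha y)$ is bounded, because $\alpha$ is a separable polynomial composed with a power of $\tau$. So the level of $\epsilon(bx)$, for $b\in R^g$, defines a finite filtration of $D^g$ by subspaces.

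Choose a basis adapted to this filtration, consisting of rows over $R$, and replace $x$ and the $y_i$ by the corresponding combinations of their entries. We obtain $x=(x_0,x_1,\dots,x_s)$ and levels $0<\gamma_1<\dots<\gamma_s$, such that $\epsilon(bx_j)$ has level $\gamma_j$ for every $j\ge1$ and every nonzero row $b$ over $R$. The entries of the possibly empty block $x_0$ have standard $\epsilon$. After applying a power of $f$ to them, they lie in $U$.

For $j\ge1$, choose $n_j$ such that $hn_j$ has level $\gamma_j$ and bounds $\epsilon$ on the entries of $x_j$. Let $\iota_j$ be the automorphism $y\mapsto y^{Q_j}$ of the ultrapower of $K^{\alg}$, where $Q_j=p^{hn_j}$, and let $z_j=\iota_j(x_j)$. Then $z_j$ is a tuple from $U$, and $\iota_j(b)z_j=(bx_j)^{Q_j}\notin k$ for every nonzero row $b$ over $R$. On the other hand, $\iota_j$ maps $K^{\sep}(x_0,\dots,x_{j-1})$ into $k$. So the transcendence degree of $z_j$ over $k$ is at most that of $x_j$ over $K(x_0,\dots,x_{j-1})$. Summing over $j$, we see that the field $L=kK(x_0,z_1,\dots,z_s)$ satisfies
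\begin{equation}
\label{E:trdeg}
\trdeg_kL\le\nu+\trdeg_KK(x).
\end{equation}
Finally, let $u_1,\dots,u_\nu$ be a transcendence basis of $K$. The ratios $Q_{j+1}/Q_j$ are infinite, so distinct standard monomials in the $u_m^{Q_j}$ are distinct nonstandard monomials in the $u_m$. Hence the fields $\iota_j(K^{\sep})$ are algebraically independent over $\Fp$. Thus $x_0,z_1,\dots,z_s$ satisfy the hypotheses of Theorem~\ref{T:AS}.

\emph{Step 2.} We construct relations among their periods. Represent $n_j$ by integers $n_j(i)$, and let $n_0(i)=0$. Let $v_i$ be obtained from $y_i$ by applying $f^{n_j(i)}$ to the $j$-th block. For almost all $i$, it is a tuple from $K^{\sep}$ of rank at most $\rho$. Choose division sequences $\tilde v_i$ whose $n_j(i)$-th terms on the $j$-th block are the entries of $y_i$. On the block $j=0$ they induce division sequences $\tilde x_0$. By Definition~\ref{D:period}, for each standard $n$, the classes of the $\Pi(\tilde v_i)$ modulo $p^n$-th powers represent the class modulo $U^{p^n}$ of
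$$\omega=\big(\Pi(\tilde x_0),w_1z_1,\dots,w_sz_s\big).$$

There are at least $g-\rho$ independent rows $b\in R^g$ with $bv_i=0$. For each of them $b\tilde v_i\in T$, and so $\overline{b}\,\Pi(\tilde v_i)\in\Pi(T)$ by \eqref{E:linear}. The $\OO$-module generated by $\Pi(T)$ has rank at most $r$. Hence the entries of $\Pi(\tilde v_i)$ generate an $\OO$-module of rank at most $\rho+r$. This module is torsion-free, so the module of their relations is a direct summand of $\OO^g$.

We may assume that $l=g-\rho-r$ is positive. Then there is an $l\times g$ matrix $a_i$ over $\OO$ which kills $\Pi(\tilde v_i)$ and whose constant term has rank $l$. Since $\OO$ is compact, the $a_i$ converge along the ultrafilter to a matrix $a$ of rank $l$. For each $n$ we have $a\equiv a_i\pmod{\tau^n}$ for almost all $i$, and so $a\omega=0$ in $\MM(U)$. Theorem~\ref{T:AS} and \eqref{E:trdeg} give $l\le\trdeg_KK(x)$. This proves \eqref{E:weak}.

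\emph{Step 3.} We remove the term $r$ and the assumption on $x$. After replacing the entries of $x$ by suitable combinations over $R$, we may write $x=(x',\beta)$, where $x'$ is a $g_1$-tuple which is independent modulo $K^{\alg}$, $\beta$ is an independent $g_2$-tuple from $K^{\alg}$, and $g_1+g_2=\rk(x)$. We may assume that $y_i=(y_i',\beta)$ for all $i$.

Fix $N\ge1$. The tuples $(y'_{i_1},\dots,y'_{i_N})$ have rank at most $g_2+N(\rho-g_2)$. Give $I^N$ the iterated ultrafilter (``for almost all $i_1$, for almost all $i_2$, and so on''), and let $\mathbf x$ be the class of these tuples. Each of its $N$ blocks satisfies the same equations over $K$ as $x'$, so $\trdeg_KK(\mathbf x)\le N\trdeg_KK(x)$. Moreover, $\mathbf x$ is independent modulo $K^{\alg}$. Indeed, suppose that $\sum_jb_jy'_{i_j}$ is almost everywhere constant, and let $j$ be the last index with $b_j\ne0$. Fixing $i_1,\dots,i_{j-1}$ suitably, we see that $b_jy'_i$ is constant for almost all $i$, contrary to the choice of $x'$. Now \eqref{E:weak}, applied to $\mathbf x$, reads
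$$Ng_1\le g_2+N(\rho-g_2)+r+N\trdeg_KK(x).$$
We divide by $N$ and let $N$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ZP}]
We enlarge $K$ so that $X$ is defined over $K$. Suppose that the irreducible subvarieties $Y_i\subset X$, for $i\in I$, satisfy $\delta(Y_i)<\delta(X)$ and have dense union. Replacing $Y_i$ by a component of $X\cap\langle Y_i\rangle$ which contains it does not increase the defect. So we may assume that each $Y_i$ is defined over $K^{\alg}$. After passing to a subfamily with dense union, $\dim Y_i=d$ and $\dim\langle Y_i\rangle=\rho$ do not depend on $i$, and the same $d$ coordinates are algebraically independent on every $Y_i$.

Let $K'=K(u_1,\dots,u_d)$, where the $u_j$ are new variables. Each $Y_i$ has a generic point $y_i$ over $K^{\alg}$ with entries in $K'^{\alg}$, whose $d$ chosen coordinates are $u_1,\dots,u_d$. It has rank $\rho$. Choose an ultrafilter on $I$ which contains $\{i\mid Y_i\not\subset Z\}$ for every proper closed subset $Z\subset X$. The class $x$ of the $y_i$ is then a generic point of $X$ over $K^{\alg}$, and the $u_j$ are among its entries. Proposition~\ref{P:ultra}, for the field $K'$, gives
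$$\dim\langle X\rangle=\rk(x)\le\rho+\dim X-d.$$
This says that $\delta(X)\le\delta(Y_i)$, which is a contradiction.

An optimal subvariety $Y\ne X$ has $\delta(Y)<\delta(X)$. So it lies in one of finitely many proper irreducible subvarieties of $X$, and it is optimal there. Statement~\ref{S:ZP} follows by induction on the dimension, after passing to irreducible components.
\end{proof}

The analogue of Conjecture~\ref{C:ZP} is the case where the $Y$ are points.

\begin{corollary}
\label{C:points}
Let $X\subset\Ga^g$ be irreducible and not contained in a proper special subvariety. Then the points of $X$ which lie in special subvarieties of codimension greater than $\dim X$ are not Zariski dense in $X$. In particular, if $X$ is a curve, only finitely many of its points satisfy two independent linear relations over $R$.
\end{corollary}

\begin{proof}
Such a point has defect less than $g-\dim X=\delta(X)$.
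\end{proof}

We also obtain Theorem~\ref{T:SG} for submodules of finite rank, inseparable division points included, and we identify the subgroups without any hypothesis on the torsion.

\begin{corollary}
\label{C:ML}
Let $\Gamma\subset\Ga^g(\Omega)$ be a $\phi$-submodule of finite rank and let $X\subset\Ga^g$ be a subvariety. Then there are $\gamma_1,\dots,\gamma_m\in\Gamma$ and special subgroups $H_1,\dots,H_m$ such that
$$X(\Omega)\cap\Gamma=\bigcup_{1\le i\le m}\big(\gamma_i+(H_i(\Omega)\cap\Gamma)\big).$$
\end{corollary}

\begin{proof}
We may assume that $X$ is irreducible and that $X(\Omega)\cap\Gamma$ is dense in $X$. Let $\beta$ be a maximal independent tuple of coordinates of elements of $\Gamma$, and let $n$ be its length. The points $(y,\beta)$ with $y\in X(\Omega)\cap\Gamma$ have defect $n$. By Theorem~\ref{T:ZP}, $\delta(X\times\{\beta\})\le n$. So $X\times\{\beta\}$ is killed by a matrix $(b\;\;b')$ over $R$ with at least $g-\dim X$ independent rows. Since $\beta$ is independent, the rows of $b$ are independent. Thus $X$ lies in a translate of the kernel of $b$, which has dimension at most $\dim X$. So $X$ is a translate of the identity component of this kernel.
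\end{proof}

\begin{remark}
The hypothesis on the modular transcendence degree is necessary. If $\phi$ is defined over a finite field, then every element of $\Fp^{\alg}$ is a torsion point. The curve $xy=1$ then contains infinitely many points of defect $0$, although it is not a translate of an algebraic subgroup. Hence, among the Drinfeld modules of finite characteristic, Theorem~\ref{T:ZP} covers exactly those for which the Zilber-Pink statement is true.
\end{remark}

\begin{remark}
One cannot use $\End(\phi)$ in place of $R$ in Definition~\ref{D:special}, as an example from \cite{Gh} shows. Let $A=\Fp[t]$ and $\phi_t=\tau+u\tau^3$ with $u$ transcendental, and let $\zeta\in\mathbb{F}_{p^2}\setminus\Fp$. Since $\zeta$ commutes with $\phi_{t^2}$, the line $y=\zeta x$ contains infinitely many torsion points. It is special in our sense, but it is not stable under $\phi_t$.
\end{remark}

\end{document}
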